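\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Arnold Conjecture on $T^{2n}$}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{Hamiltonian Homeomorphisms, the H\"older Exponent $1/3$ and the Arnold Conjecture on $T^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the regularity at which the theorem of Conley and Zehnder breaks down. We show that every closed connected symplectic manifold of dimension at least four has a Hamiltonian homeomorphism with a single fixed point which, together with its inverse, is H\"older continuous of exponent $1/3$. It is smooth away from the fixed point and almost Lipschitz at it. On tori the exponent is optimal: if $\alpha>1/3$, a limit of Hamiltonian diffeomorphisms which are uniformly bi-$\alpha$-H\"older, and uniformly almost Lipschitz at their fixed points, has at least $2n+1$ fixed points. Without the condition at the fixed points, the same holds for $\alpha>\sqrt2-1$.
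\end{abstract}

\section{Introduction}

In the 1960s Arnold predicted that a Hamiltonian diffeomorphism of a closed symplectic manifold cannot have fewer fixed points than a smooth function has critical points. The model case is the torus $T^{2n}=\R^{2n}/\Z^{2n}$.

\begin{theorem*}
Every Hamiltonian diffeomorphism of $T^{2n}$ has at least $2n+1$ fixed points.
\end{theorem*}

\noindent
This was proved by Conley and Zehnder \cite{CZ}. Starostka and Waterstraat \cite{SW} derived it, for Hamiltonians of class $C^2$, from a cup-length on the $E$-cohomological Conley index. Arnold's prediction holds on all closed symplectically aspherical manifolds \cite{RO}, but it has recently been disproved on other manifolds \cite{OAI,Jiao,BK,OneTwo}.

On the torus, what remains is to understand how much regularity the theorem needs. Its statement makes sense for \emph{Hamiltonian homeomorphisms}, the homeomorphisms which are uniform limits of Hamiltonian diffeomorphisms. For these it holds on surfaces \cite{Mat}. However, Buhovsky, Humili\`ere and Seyfaddini \cite{BHS1} constructed Hamiltonian homeomorphisms with a single fixed point in every dimension from four on. Their maps arise from an infinite iteration, and we know of no earlier example with a H\"older modulus of continuity.

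The aim of this paper is to locate the transition between these two results on the H\"older scale. One might expect it at the exponent $1/2$, since below $1/2$ the H\"older norm of a loop no longer controls its action. This is not so.

Firstly, we construct on every closed connected symplectic manifold of dimension at least four a bi-H\"older Hamiltonian homeomorphism of exponent $1/3$ with one fixed point (Theorem \ref{thm-counter}). As in \cite{BHS1}, we join the fixed points by an invariant tree and collapse it. A smooth map cannot have such a tree if the actions of its fixed points differ. Our new device is to concentrate the whole discrepancy of actions in explicit twists on cones with a common vertex, so that only finitely many modifications are needed. A twist which changes the action by a fixed amount in a region of size $r$ makes about $r^{-2}$ turns. It therefore moves points at distance $r^3$ to distance $r$, which explains the exponent.

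Secondly, we show that the actions of nearby fixed points are controlled by H\"older norms of exponent below $1/2$ (Theorem \ref{thm-action}). The idea is that a dilation rescales all actions, whereas its commutator with a H\"older map is $C^0$-small.

Finally, we deduce the Arnold conjecture on $T^{2n}$ for limits of uniformly bi-$\alpha$-H\"older Hamiltonian diffeomorphisms with $\alpha>\sqrt2-1$. If the maps are also almost Lipschitz at their fixed points, as our counterexamples are, every $\alpha>1/3$ suffices (Theorem \ref{thm-arnold}). In this class the threshold is therefore exactly $1/3$. We do not know whether the condition at the fixed points can be dropped for $1/3<\alpha\leq\sqrt2-1$.

Section 2 contains the definitions and the statements of three tools. The main theorems are stated and deduced from these tools in Section 3, and the tools are proved in Section 4.

\section{H\"older Classes, Actions and Invariant Trees}

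\subsection{H\"older Classes of Hamiltonian Homeomorphisms}

Let $(M,\omega)$ be a closed symplectic manifold with a Riemannian distance $d$.

\begin{defi}\label{def-class}
Let $0<\alpha\leq\beta\leq1$ and $A\geq1$. A Hamiltonian diffeomorphism $\phi$ is \emph{$(\alpha,\beta,A)$-bounded} if
\begin{align}
d(\phi^{\pm1}(x),\phi^{\pm1}(x'))&\leq A\,d(x,x')^\alpha &&\text{for all } x,x'\in M,\label{H1}\\
d(\phi^{\pm1}(x),x')&\leq A\,d(x,x')^\beta &&\text{for all } x\in M,\ x'\in\Fix(\phi).\label{H2}
\end{align}
We denote by $\Ham^{\alpha,\beta}(M)$ the set of uniform limits of sequences of $(\alpha,\beta,A)$-bounded Hamiltonian diffeomorphisms, where $A$ may depend on the sequence. We set $\Ham^\alpha(M)=\Ham^{\alpha,\alpha}(M)$.
\end{defi}

\noindent
These classes do not depend on $d$, and they consist of bi-$\alpha$-H\"older Hamiltonian homeomorphisms. Note that the bounds are required of the approximating maps and not only of the limit. For $\beta=\alpha$, condition \eqref{H2} follows from \eqref{H1}. By \emph{almost Lipschitz} we mean that $\beta$ is close to $1$.

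\subsection{The Action of Nearby Fixed Points}

A Hamiltonian isotopy of $T^{2n}$ lifts to $\R^{2n}$, which has coordinates $z=(q,p)$. The fixed points of the lifted time-one map $\phi$ correspond to the contractible $1$-periodic orbits. If
\begin{equation}\label{primitive}
dF=\phi^*(p\,dq)-p\,dq,
\end{equation}
then the action $\mathcal A(x)$ of such an orbit is $F(x)$, up to a common sign and a common additive constant.

\begin{theorem}\label{thm-action}
Let $\alpha<1$ and $\vartheta:=2+\beta-1/\alpha>0$. There are $C,\rho_0>0$, depending only on $n,\alpha,\beta,A$, with the following property. If $x_0,x_1$ are fixed points of the lift of an $(\alpha,\beta,A)$-bounded Hamiltonian diffeomorphism of $T^{2n}$ and $|x_0-x_1|\leq\rho_0$, then
\[|\mathcal A(x_0)-\mathcal A(x_1)|\leq C|x_0-x_1|^\vartheta.\]
\end{theorem}

\subsection{Moving Curves and Collapsing Trees}

The next statement is the quantitative $h$-principle for curves of \cite{BHS1}, which goes back to \cite{BO}. We need it for properly embedded curves and shall therefore recall its proof.

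\begin{prop}\label{prop-curves}
Let $W$ be a symplectic manifold of dimension at least four with a Riemannian distance $d$. Let $\Gamma$ be a finite disjoint union of real lines and $c_0,c_1:\Gamma\to W$ proper embeddings. Suppose that they are joined by a homotopy which is stationary outside a compact set, has symplectic area zero over each line, and moves every point within a set of diameter less than $\eps$. Then there is a compactly supported Hamiltonian diffeomorphism $\kappa$ with $\kappa\circ c_0=c_1$ and $d(z,\kappa(z))<10\eps$ for all $z$.
\end{prop}

\noindent
Our last tool says that an invariant tree of a smooth map can be collapsed with an arbitrarily small loss of regularity. Let $e_1,\dots,e_k\in\R^{2n}$ be distinct unit vectors and $T=\bigcup_i[0,e_i]$.

\begin{prop}\label{prop-collapse}
Let $g$ be a symplectic embedding of a neighbourhood of $T$ into $\R^{2n}$ which maps every edge onto itself, fixes the vertices, and is affine near each vertex. Let $\mathcal U$ be a neighbourhood of $\bigcup_i[0,3e_i]$, let $\mathcal L$ be a closed cone containing no $e_i$, and let $0<\beta<1$. Then there are Hamiltonian diffeomorphisms $\Psi_N$, $N\in\mathbb N$, supported in a fixed compact subset of $\mathcal U$, and a symplectomorphism $\Psi:\R^{2n}\setminus T\to\R^{2n}\setminus\{0\}$ with the following properties.
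\begin{itemize}
\item[(i)] On each compact subset of the domain of $\Psi^{\pm1}$ we have $\Psi_N^{\pm1}=\Psi^{\pm1}$ for large $N$.
\item[(ii)] $\Psi_N(e_i)=e^{-N/2}e_i$. Moreover, $\Psi_N$ is the identity on $\mathcal L$ and on the ball $\{|z|\leq e^{-N/2}/10\}$.
\item[(iii)] Every neighbourhood of $T$ contains $\Psi_N^{-1}(B)$ for all large $N$, provided that the ball $B$ about $0$ is small enough. On such a small ball the maps $\Psi_Ng^{\pm1}\Psi_N^{-1}$ are $\beta$-H\"older, uniformly for large $N$.
\end{itemize}
\end{prop}

\section{The Arnold Conjecture in H\"older Classes}

We can now state our main results.

\begin{theorem}\label{thm-counter}
Let $(M,\omega)$ be closed and connected of dimension $2n\geq4$, and let $1/3\leq\beta<1$. Then there is $\Phi\in\Ham^{1/3,\beta}(M)$ which has exactly one fixed point and is smooth away from it.
\end{theorem}

\begin{theorem}\label{thm-arnold}
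If $\alpha(2+\beta)>1$, then every element of $\Ham^{\alpha,\beta}(T^{2n})$ has at least $2n+1$ fixed points.
\end{theorem}

\begin{cor}
Let $n\geq2$ and $0<\alpha<1$.
\begin{itemize}
\item[(i)] There is a $\beta<1$ such that the Arnold conjecture holds in $\Ham^{\alpha,\beta}(T^{2n})$ if and only if $\alpha>1/3$.
\item[(ii)] In $\Ham^\alpha(T^{2n})$ it fails for $\alpha\leq1/3$ and holds for $\alpha>\sqrt2-1$.
\end{itemize}
\end{cor}

\noindent
The corollary is immediate, because the classes grow when the exponents decrease. Throughout, $C$ denotes a constant which may change from line to line.

\subsection{Proof of Theorem \ref{thm-arnold}}

We may assume that $\alpha<1$. Let $\phi_k\to\phi$ be as in Definition \ref{def-class}, and let $H_k$ generate $\phi_k$. The lifts $\tilde\phi_k$ have displacement of mean zero, so they converge uniformly to a lift $\tilde\phi$ of $\phi$. We may suppose that the fixed points of $\tilde\phi$ project to finitely many points $x^1,\dots,x^r\in T^{2n}$.

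We use the spectral invariants $c(a,H)$, $0\neq a\in H_*(T^{2n};\Z/2)$, of \cite{Schwarz}. They are continuous in $H$ and lie in the action spectrum, which has measure zero. They satisfy
\[c(a\cap b,H\#K)\leq c(a,H)+c(b,K)\qquad\text{if } a\cap b\neq0,\]
and for a $C^2$-small autonomous Hamiltonian they are the classical min-max values.

The following uniform Lusternik--Schnirelmann inequality is an argument from \cite{BHS2}. Let $f\leq0$ be a smooth function whose zero set is a union of small disjoint closed balls around the $x^i$. If $t_0>0$ is small and $k$ is large, then $\tilde\phi_k\circ\tilde\phi^t_f$ has no fixed points over the complement of these balls for $0\leq t\leq t_0$. Its fixed points and their actions thus do not depend on $t$, and neither does $c(a,H_k\#tf)$.

Let $b_1,\dots,b_{2n}$ be the classes of the coordinate subtori of codimension one. They have representatives which avoid the balls, so $\hbar:=-\max_jc(b_j,t_0f)>0$. Whenever $a\cap b_j\neq0$, we obtain
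\[c(a\cap b_j,H_k)=c(a\cap b_j,H_k\#t_0f)\leq c(a,H_k)-\hbar .\]
As $b_1\cap\dots\cap b_{2n}\neq0$, the action spectrum of $H_k$ contains $2n+1$ values at mutual distance at least $\hbar$, and $\hbar$ does not depend on $k$.

On the other hand, the fixed points of $\tilde\phi_k$ project to $r$ clusters whose diameters tend to zero. By Theorem \ref{thm-action}, the actions within one cluster differ by less than $\hbar$ when $k$ is large. Hence $r\geq2n+1$. \qed

\subsection{Proof of Theorem \ref{thm-counter}}

\subsubsection*{Step 1: A map with linear fixed points}

We choose a Morse function $f$ with a critical point $o$ of index $n$. By the Morse lemma we can prescribe, in a Darboux chart around each critical point, any quadratic form of the correct index. Up to additive constants, we take $\ip qp$ at $o$. At the other critical points which are not extrema we take $q_1p_1+Q$, where $Q$ is a form in the remaining variables. At the extrema we take $\pm I$, where $I=\sum_jI_j$ and $I_j=\pi|z_j|^2$. We replace $f$ by $\delta f$, with $\delta>0$ so small that its time-one map fixes only the critical points (cf.\ \cite{Yorke}).

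We need an unstable ray at every fixed point, and so we modify the extrema. Consider a minimum; maxima are treated by changing signs. Let $0\leq b\leq1$ be a cut-off function with small support, equal to $1$ near $0$, such that $|Ib'(I)|<\delta/2$. We replace $\delta I$ by
\[\delta I+(1-2\delta)I_1b(I)\]
and still call the resulting function $f$. All derivatives $\partial f/\partial I_j$ lie in $(0,1)$, so no fixed point is created. On a small ball $B''$ we now have $f=I_1+\delta Q_0$, where $Q_0=-I_1+I_2+\dots+I_n$. The flow of $I_1$ is $1$-periodic, so $f$ and $\delta Q_0$ have the same time-one map on $B''$.

Since $n\geq2$, the form $Q_0$ is indefinite. Hence there is a diffeomorphism $h$, supported in a smaller concentric ball $B'$ and linear near the centre, such that $Q_0\circ h$ has the form $q_1p_1+Q$ near the centre. If we obtain $h$ by rescaling a fixed model, the Hessian of $Q_0\circ h$ is bounded independently of $B'$ and $\delta$. So for small $\delta$ the time-one map of $\delta Q_0\circ h$ fixes only the centre.

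Let $\phi_0$ be this map on each of the balls $B''$, and the time-one map of $f$ elsewhere. It is a Hamiltonian diffeomorphism, since it differs from the time-one map of $f$ by one which is supported in the balls $B'$. Its fixed points $o,x_1,\dots,x_k$ are nondegenerate, and $\phi_0$ is linear near each of them. We write $\theta$ for the linear map at $o$.

We equip $W=M\setminus\Fix(\phi_0)$ with a Riemannian metric which equals $|dz|^2/|z|^2$ near each puncture, and denote its distance by $d_*$. Then
\[m:=\inf_{z\in W}d_*(z,\phi_0(z))>0 .\]
We fix $\eps<m/30$ smaller than the injectivity radius. We also fix distinct unit vectors $e_1,\dots,e_k$ in the stable subspace of $\theta$, and note that $\theta$ preserves the rays $\R_+e_i$.

\subsubsection*{Step 2: Almost invariant curves}

We claim that there are disjoint proper embeddings $\gamma_i:\R\to W$ with two properties. For $s\ll0$, the curve $\gamma_i$ is a trajectory on an unstable ray at $x_i$, and for $s\gg0$ it is a trajectory on $\R_+e_i$. Moreover,
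\begin{equation}\label{almost}
d_*(\gamma_i(s),\gamma_i'(s))<\eps\quad\text{for all } s,\qquad\text{where } \gamma_i'(s):=\phi_0^{-1}(\gamma_i(s+1)).
\end{equation}
Note that $\gamma_i'(s)=\gamma_i(s)$ for large $|s|$.

Let $Y$ be a complete vector field which preserves a finite volume on a connected open set. Any two points of this set are joined by a curve $\gamma$ which is a trajectory near its ends and has $|\dot\gamma-Y(\gamma)|$ as small as we please. Indeed, recurrent points are dense. Two nearby points can thus be joined by moving slowly onto the orbit of a nearby recurrent point, following it until it returns, and moving slowly off it. Connectedness then gives the general case.

We apply this to $X_f$ on $W$ with the closed balls $\overline{B'}$ removed, and to the field of $\delta Q_0\circ h$ on each punctured ball $B''$. Both fields have time-one map $\phi_0$ on their domains, and they coincide on the invariant set $\{z_1=0\}\cap(B''\setminus\overline{B'})$. If $x_i$ is an extremum, we pass from one field to the other by following a trajectory in this set for time $2$.

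The fields are $C^1$-bounded in our metric, so Gronwall's inequality gives \eqref{almost}. A small perturbation of compact parts makes the curves embedded and disjoint, which proves the claim. The short geodesics from $\gamma_i(s)$ to $\gamma_i'(s)$ form a homotopy, and we denote its symplectic area by $\eta_i$.

\subsubsection*{Step 3: Twists on cones and an invariant tree}

We choose pairwise disjoint, very small transverse circles in the standard contact sphere $S^{2n-1}$, one through each $e_i$. All transverse circles have contactomorphic neighbourhoods \cite{Geiges}. Lifting to the symplectisation, we obtain symplectic embeddings
\[j_i:\{(\zeta,w)\in\C\times\C^{n-1}:\ \zeta\neq0,\ |w|\leq\sigma|\zeta|\}\to\R^{2n}\setminus\{0\}\]
which are homogeneous of degree one and map $\R_+\times\{0\}$ onto $\R_+e_i$. If the circles are parametrised so that the contact form is constant on their velocity, then $|j_i(\zeta,0)|/|\zeta|$ is constant. For small $\sigma$, the images of the $j_i$ are therefore disjoint, and the image of each set $\{|\zeta|=\text{const}\}$ has diameter less than $\eps$ in the metric $|dz|^2/|z|^2$.

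Let $\chi$ be a cut-off function which is $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$. On the image of $j_i$, in the chart at $o$, we set
\[H=\pm\eta_i\,\chi\Big(\frac{|w|}{\sigma|\zeta|}\Big)\,\chi\Big(\frac{|\zeta|}{r}\Big),\]
and we extend $H$ by zero. Here $r$ is so small that the support of $H$ meets the curves $\gamma'_i$ only in their straight ends at $o$. The function $H$ is smooth away from $o$, and its flow $\tau^t$ preserves $|\zeta|$ and $|w|$. Thus every orbit has $d_*$-diameter less than $\eps$, and $\tau=\tau^1$ extends to a homeomorphism of $M$.

The function $H$ vanishes on one end of $\gamma'_i$ and equals $\pm\eta_i$ on a neighbourhood of the other end. Hence the homotopy $\tau^{-t}\circ\gamma_i'$ is stationary at both ends, and its area is $-\eta_i$ for the right choice of sign.

Proposition \ref{prop-curves} now applies, with $2\eps$ in place of $\eps$. It yields $\kappa$, compactly supported in $W$, such that $\kappa\circ\gamma_i=\tau^{-1}\circ\gamma_i'$ for all $i$. We set
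\[\phi=\phi_0\circ\tau\circ\kappa,\qquad\text{so that}\qquad\phi(\gamma_i(s))=\gamma_i(s+1).\]
Since $\tau\circ\kappa$ moves points by less than $21\eps<m$, we have $\Fix(\phi)=\Fix(\phi_0)$. Thus the closure $T$ of the union of the curves $\gamma_i$ is an invariant tree which contains all fixed points of $\phi$.

To approximate $\phi$, let $\tau_N$ be the time-one map of the smooth function $H\cdot(1-\chi(|\zeta|/r_N))$, where $r_N\to0$ will be chosen below. The Hamiltonian diffeomorphisms $\phi_N=\phi_0\circ\tau_N\circ\kappa$ also satisfy $\Fix(\phi_N)=\Fix(\phi_0)$.

The map $\tau_N$ rotates $\zeta$ and $w$ by angles whose gradients are $O(|\zeta|^{-3})$. Near $o$ we therefore have, uniformly in $N$,
\[|\tau_N^{\pm1}(z)|\leq C|z|,\qquad|D\tau_N^{\pm1}(z)|\leq C|z|^{-2}.\]
Let $|z'|\leq|z|$. We use the second bound if $|z-z'|\leq|z|^3$ and the first one otherwise, and obtain
\begin{equation}\label{third}
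|\tau_N^{\pm1}(z)-\tau_N^{\pm1}(z')|\leq C|z-z'|^{1/3}.
\end{equation}

\subsubsection*{Step 4: The collapse}

We prolong each edge of $T$ slightly beyond $x_i$. By the neighbourhood theorem for isotropic submanifolds, there is a Darboux chart, defined on a neighbourhood $\mathcal U$ of $\bigcup_i[0,3e_i]$, in which $T=\bigcup_i[0,e_i]$. We can choose it to be the given chart near $o$, and an affine image of the given chart near each $x_i$. We work in this chart.

Let $\mathcal L_0$ be the closure of $\bigcup_ij_i(\{\sigma/2\leq|w|/|\zeta|\leq\sigma\})$ and $\mathcal L=\mathcal L_0\cup\theta(\mathcal L_0)$. The cone $\mathcal L$ contains no $e_i$. Near $0$ we have $\phi=\theta\circ\tau$, and $\tau$ is the identity outside $\mathcal L_0$. So there is a smooth symplectic map $g$ near $T$ which equals $\theta$ near $0$ and $\phi$ near $T\setminus\{0\}$.

We apply Proposition \ref{prop-collapse}, extend $\Psi_N$ and $\Psi$ by the identity outside $\mathcal U$, and set
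\[\Phi_N=\Psi_N\phi_N\Psi_N^{-1},\qquad\Phi=\Psi\phi\Psi^{-1}\quad\text{on } M\setminus\{o\}.\]
The map $\Phi$ is a diffeomorphism of $M\setminus\{o\}$ without fixed points. By (i), $\Phi_N^{\pm1}=\Phi^{\pm1}$ on each compact subset of $M\setminus\{o\}$ for large $N$. By (ii), the fixed points of $\Phi_N$ are $0$ and the points $e^{-N/2}e_i$. It remains to verify \eqref{H1} and \eqref{H2} on a small ball $B$ about $0$.

Let $A_N$ be the union of $\mathcal L_0$ and the sets $j_i(\{|\zeta|\leq r_N\})$. It is closed and $\tau_N$-invariant, and near $0$ the map $\tau_N$ is the identity outside $A_N$. We choose $r_N$ so small that $A_N$ and $\theta(A_N)$ lie in $\mathcal L\cup\{|z|\leq e^{-N/2}/10\}$. Then $\Psi_N$ is the identity on both sets, and so
\begin{equation}\label{twocases}
\Phi_N=\theta\circ\tau_N\ \text{ on } B\cap A_N,\qquad\Phi_N=\Psi_Ng\Psi_N^{-1}\ \text{ on } B\setminus A_N .
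\end{equation}
By \eqref{third} and (iii), both maps on the right are uniformly $1/3$-H\"older on $B$. If $z\in A_N$ and $z'\notin A_N$, we split the segment between them at a point of $\partial A_N$, where the two maps agree. Hence $\Phi_N$ is uniformly $1/3$-H\"older.

Now let $x'$ be a fixed point of $\Phi_N$. It is also fixed by $\Psi_Ng\Psi_N^{-1}$, so (iii) gives \eqref{H2} for $z\notin A_N$. If $z\in A_N$, then either $x'=0$, or $|z|\leq|x'|/10$, or the angle between $z$ and $x'$ is bounded below. In each case
\[|\Phi_N(z)-x'|\leq C(|z|+|x'|)\leq C|z-x'|.\]
The inverse is treated in the same way, with $\theta(A_N)$ in place of $A_N$.

Consequently the $\Phi_N$ are $(1/3,\beta,A)$-bounded for a common $A$ and all large $N$. They converge uniformly to the extension of $\Phi$ by $\Phi(o)=o$. \qed

\section{Proof of Theorem \ref{thm-action} and Propositions \ref{prop-curves} and \ref{prop-collapse}}

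\subsection{Proof of Theorem \ref{thm-action}}

We first recall the min-max selector of Chaperon and Viterbo \cite{Chaperon,Viterbo}. Consider an isotopy of $\R^{2n}$ whose Hamiltonian has bounded first and second derivatives. It lifts to an isotopy of $\R^{2n}\times\R$ which preserves $dt-p\,dq$. Its end map has the form $\hat g(z,t)=(g(z),t+F(z))$, with $F$ as in \eqref{primitive}. We always regard $\hat g$ together with the homotopy class of its isotopy. Writing $g(q,p)=(Q,P)$ and $G=F+\ip p{q-Q}$, we have
\[dG=(P-p)\,dQ+(q-Q)\,dp .\]
If $g$ is $C^1$-close to the identity, then $G$ is a function $S(Q,p)$. In general, we cut the isotopy into short pieces and compose by the rule
\begin{equation}\label{compose}
S_{g'g}(Q,p;u,v,\xi,\xi')=S_g(u,p;\xi)+S_{g'}(Q,v;\xi')+\ip{v-p}{Q-u}.
\end{equation}
This gives a function $S(y;\xi)$ of $y=(Q,p)$ and auxiliary variables $\xi$. The critical points of $S(y;\cdot)$ correspond to the points $z$ for which $(Q,p)=y$. We call them the \emph{points over $y$}. At such a point,
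\begin{equation}\label{crit}
S=G(z),\qquad\partial_yS=(P-p,q-Q).
\end{equation}

After a translation of $\xi$, the function $S(y;\cdot)$ is a nondegenerate quadratic form plus a function with bounded gradient. It thus has a min-max value $\mu(\hat g,y)$, which we take with coefficients in $\Z/2$. We use the following standard facts.
\begin{itemize}
\item The min-max value is a critical value. It does not change under subdivision of the isotopy, or under homotopies of the isotopy with fixed end map $\hat g$.
\item Min-max values are additive under direct sums.
\item In a smooth family $S_u$ of such functions the min-max value is Lipschitz in $u$. Its derivative is bounded by the maximum of $|\partial_uS_u|$ on the critical set.
\end{itemize}
Suppose that a family $\hat g_u$ is generated by the Hamiltonian $K_u$, which means that $K_u(g_u(z))=\partial_uF-\ip P{\partial_uQ}$. Differentiating the first identity in \eqref{crit} then shows that $\partial_uS_u=K_u(g_u(z))$ at critical points.

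Let $\hat T_a$ be the lift of the translation by $a=(a_q,a_p)$ which is generated by $\ell_a=\ip{a_p}q-\ip{a_q}p$. We also set $\hat Z_c(z,t)=(z,t+c)$ and $\hat D_s(z,t)=(e^sz,e^{2s}t)$. It follows from the construction that
\begin{equation}\label{covariance}
\begin{gathered}
\mu(\hat Z_c\hat g,y)=\mu(\hat g,y)+c,\qquad\mu(\hat T_a^{-1}\hat g\hat T_a,y)=\mu(\hat g,y+a),\\
\mu(\hat D_s^{-1}\hat g\hat D_s,0)=e^{-2s}\mu(\hat g,0).
\end{gathered}
\end{equation}
We call $g$ \emph{$\rho$-small} if $|g(z)-z|\leq(\rho+|z|)/10$ for all $z$.

\begin{lemma}\label{lem-small}
Let $g$ and $g'$ be $\rho$-small.
\begin{itemize}
\item[(i)] If $z$ is a point over $0$, then $|z|\leq\rho$ and $|g(z)|\leq\rho$.
\item[(ii)] If $|y|\leq\rho$, then $|\mu(\hat g,y)-\mu(\hat g,0)|\leq\rho^2$.
\item[(iii)] $|\mu(\hat g'\hat g,0)-\mu(\hat g',0)-\mu(\hat g,0)|\leq\rho^2$.
\end{itemize}
\end{lemma}

\begin{proof}
If $z$ lies over $y$, then $|z-y|\leq|g(z)-z|$. Hence
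\[|\partial_yS|=|g(z)-z|\leq(\rho+|y|)/9,\]
which gives (i) and (ii). For (iii) we consider the family
\[S_g(\lambda u,0;\xi)+S_{g'}(0,\lambda v;\xi')-\ip uv,\qquad0\leq\lambda\leq1 .\]
By \eqref{compose}, its min-max value is $\mu(\hat g'\hat g,0)$ at $\lambda=1$. At $\lambda=0$ it is $\mu(\hat g,0)+\mu(\hat g',0)$. At a critical point we have $v=\lambda\,\partial_QS_g$ and $u=\lambda\,\partial_pS_{g'}$. Thus $|v|\leq(\rho+|u|)/9$ and $|u|\leq(\rho+|v|)/9$, so that $|u|,|v|\leq\rho/8$. The $\lambda$-derivative at critical points is therefore at most $2(\rho/8)^2$.
\end{proof}

\noindent
Now let $\phi$ be the lift in Theorem \ref{thm-action}. We may assume that $x_0=0$ and $F(0)=0$, and we have to estimate $\eta=F(x_1)$. After enlarging $A$, the bounds on the torus give
\[|\phi(z)-\phi(z')|\leq A\max(|z-z'|^\alpha,|z-z'|),\qquad|\phi^{-1}(z)|\leq A\max(|z|^\beta,|z|).\]
We consider the commutators
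\[\hat g_{s,a}=\hat D_s^{-1}\hat T_a^{-1}\,\hat\phi\,\hat T_a\hat D_s\,\hat\phi^{-1},\qquad g_{s,a}(z)=e^{-s}\big(\phi(e^s\phi^{-1}(z)+a)-a\big),\]
and we couple $s$ to a radius $0<\rho\leq1$ by
\begin{equation}\label{coupling}
s=\eps_0\,\rho^{1/\alpha-\beta}.
\end{equation}

\begin{lemma}\label{lem-commutator}
If $\eps_0=\eps_0(A,\alpha)$ is small and $|a|\leq2s\rho$, then $g_{s,a}$ is $\rho$-small.
\end{lemma}

\begin{proof}
Put $\lambda=1+|z|/\rho$. Then $|\phi^{-1}(z)|\leq A\lambda\rho^\beta$. So $e^s\phi^{-1}(z)+a$ differs from $\phi^{-1}(z)$ by at most
\[4A\lambda s\rho^\beta=4A\eps_0\lambda\rho^{1/\alpha}.\]
If $4A\eps_0\leq1$, its image under $\phi$ differs from $z$ by at most $A(4A\eps_0)^\alpha\lambda\rho$. The remaining terms contribute at most $3\eps_0\lambda\rho$.
\end{proof}

\noindent
The next lemma is the central step. It shows that the selector of a commutator still reflects the action at the fixed point when $s$ is as large as \eqref{coupling} allows, however large the derivatives of $\phi$ may be.

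\begin{lemma}\label{lem-doubling}
For small $\rho$ we have $|\mu(\hat g_{s,0},0)|\leq C\rho^2$.
\end{lemma}

\begin{proof}
Write $E(s)=\mu(\hat g_{s,0},0)$, and let $\rho(s)$ be defined by \eqref{coupling}. As $s\to0$, the points over $0$ tend to $0$ by Lemma \ref{lem-small}(i), and $g_{s,0}$ tends to the identity in $C^1$ near $0$. So for very small $s$ the only point over $0$ is the origin, where $G$ vanishes. Thus $E(s)=0$ for these $s$.

Next, we have
\[\hat g_{2s,0}=(\hat D_s^{-1}\hat g_{s,0}\hat D_s)\,\hat g_{s,0},\]
and both factors are $\rho(s)$-small. By \eqref{covariance} and Lemma \ref{lem-small}(iii),
\[|E(2s)-(1+e^{-2s})E(s)|\leq\rho(s)^2 .\]
Dividing by $1-e^{-4s}$, we obtain
\[\left|\frac{E(2s)}{1-e^{-4s}}-\frac{E(s)}{1-e^{-2s}}\right|\leq C\,\frac{\rho(s)^2}{s}=\frac{C}{\eps_0}\,\rho(s)^\vartheta .\]
Since $\vartheta>0$, the right hand side is a constant times a positive power of $s$. Summing over $s/2,s/4,\dots$ gives $|E(s)|\leq C\rho(s)^2$.
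\end{proof}

\noindent
Let now $\rho=|x_1|$ and $a=(1-e^s)x_1$. The dilation about $x_1$ is $\hat T_{x_1}\hat D_s\hat T_{x_1}^{-1}=\hat T_a\hat D_s$, and $\hat Z_{-\eta}\hat\phi$ is the lift of $\phi$ whose action vanishes at $x_1$. Their commutator is $\hat Z_{(1-e^{-2s})\eta}\,\hat g_{s,a}$. Applying Lemma \ref{lem-doubling} at the fixed point $x_1$ and using \eqref{covariance}, we get
\begin{equation}\label{atx1}
|(1-e^{-2s})\eta+\mu(\hat g_{s,a},x_1)|\leq C\rho^2 .
\end{equation}

The family $\hat g_{s,ua}$, $0\leq u\leq1$, is $\rho$-small by Lemma \ref{lem-commutator}. It is generated by
\[K_u(z)=e^{-2s}\big(\ell_a(\phi^{-1}(e^sz+ua))-\ell_a(e^sz)\big),\]
and $|K_u(z)|\leq Cs\rho^{1+\beta}$ for $|z|\leq\rho$. Lemma \ref{lem-small}(i) therefore gives
\[|\mu(\hat g_{s,a},0)-\mu(\hat g_{s,0},0)|\leq Cs\rho^{1+\beta}.\]
Together with Lemma \ref{lem-small}(ii) and Lemma \ref{lem-doubling}, this shows that $|\mu(\hat g_{s,a},x_1)|\leq C(\rho^2+s\rho^{1+\beta})$. By \eqref{atx1},
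\[|\eta|\leq C\Big(\frac{\rho^2}s+\rho^{1+\beta}\Big)\leq C\rho^\vartheta,\]
where we used that $\vartheta\leq1+\beta$. \qed

\subsection{Proof of Proposition \ref{prop-curves}}

The statement without the bound on $d(z,\kappa(z))$ is the $h$-principle for subcritical isotropic embeddings \cite{EM}, and it holds in any open subset of $W$. For curves the argument is short. A generic homotopy is an isotopy, as $\dim W\geq4$. By adding thin helices in a symplectic normal direction, we make the area swept up to each time vanish. Such an isotopy is induced by a compactly supported Hamiltonian.

To obtain the bound, we subdivide a compact part of $\Gamma$, outside of which the homotopy is stationary, into edges. We take them so short that the homotopy of each edge has diameter less than $\eps$. For a generic choice of the vertices and of the homotopy, the paths of the vertices are disjoint. A Hamiltonian diffeomorphism $\kappa_1$, supported in thin disjoint neighbourhoods of these paths, takes the germ of $c_0$ at each vertex to that of $c_1$. It moves points by less than $\eps$.

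For every edge $e$, the arcs $\kappa_1c_0(e)$ and $c_1(e)$ now bound a disc $D_e$ of diameter less than $3\eps$. The areas of these discs add up to zero over each line. A Hamiltonian which is supported in a tiny ball around a vertex, and constant near it, transfers any amount of area between the two adjacent discs. We can thus assume that every $D_e$ has area zero.

As the two curves agree near the vertices, we may keep the discs away from the vertices. After a small perturbation, $D_e$ meets the two curves only along the edge $e$. Moreover, different discs are disjoint if $\dim W>4$, and they meet in finitely many points if $\dim W=4$. We remove each such point by pushing one disc along an arc in the other one, across its boundary. This keeps the areas and leaves all diameters below $9\eps$.

Finally, we apply the first paragraph in disjoint thin neighbourhoods of the discs. This gives $\kappa_2$, which moves points by less than $9\eps$, and $\kappa=\kappa_2\kappa_1$ is as required. \qed

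\subsection{Proof of Proposition \ref{prop-collapse}}

We compare two Liouville flows, as is customary for Weinstein domains \cite{CE}. The first one is $E^t(z)=e^{t/2}z$, with vector field $E$. The second one will have $T$ as its skeleton.

\subsubsection*{The second Liouville flow}

For each edge we choose unitary coordinates $(x,y,w)\in\R\times\R\times\C^{n-1}$ such that $e_i=(1,0,0)$ and $dx\wedge dy$ is the symplectic form on the first plane. Let $v_0:\R\to\R$ be a smooth function with $v_0'\leq4/5$ such that
\begin{itemize}
\item $v_0(x)=x/2$ for $x\leq1/10$ and for $x\geq3$, and $v_0(x)=(x-1)/2$ near $1$;
\item $v_0$ vanishes on $[1/3,2/3]$, is positive on $(0,1/3)\cup(1,\infty)$, and is negative on $(2/3,1)$.
\end{itemize}
Let $b\geq0$ be supported in $(1/4,3/4)$ and equal to $1$ on $[1/3,2/3]$. For a small number $a>0$ we set $v=v_0-a(x-\frac12)b$, so that $v'\leq9/10$. With a cut-off function $0\leq\chi\leq1$ as in Section 3.2, we define
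\[k_i=\Big(v(x)-\frac x2\Big)\,y\,\chi\Big(\frac{|y|}{2\sigma}\Big)\chi\Big(\frac{|w|}{2\sigma}\Big),\qquad Z=E+\sum_iX_{k_i},\]
where $X_k$ has the components $\dot x=\partial_yk$ and $\dot y=-\partial_xk$.

We choose $\sigma$ independently of $a$ and so small that the following holds. The cones over the supports of the $k_i$ meet each other and $\mathcal L$ only in $0$. The star-shaped hull $K$ of these supports lies in $\mathcal U$ and in the interior of $\mathcal B=\{|z|\leq4\}$. Note that $Z$ has a Lipschitz constant $\Lambda$ which does not depend on $a$.

In the $i$-th cone, the flow $Z^t$ increases $|w|$ at the exponential rate $1/2$ and $|y|$ at a rate of at least $1/10$. In the \emph{tube} $\{|y|,|w|\leq\sigma\}$ we have
\[Z=v(x)\,\partial_x+(1-v'(x))\,y\,\partial_y+\tfrac12w\,\partial_w .\]
Consequently every orbit off $T$ leaves $\mathcal B$ for good, and the compact sets $Z^{-t}(\mathcal B)$ decrease to $T$. Near each vertex, $Z^t$ is a dilation about that vertex and so commutes with $g$. In the \emph{linear zone}, the part of the tube where $1/3\leq x\leq2/3$, the flow multiplies $(x-\frac12,y,w)$ by $(e^{-at},e^{(1+a)t},e^{t/2})$.

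We define $\Psi_N=E^{-N}Z^N$. This is the time-$N$ map of the Hamiltonian $e^{-t}\sum_ik_i\circ E^t$, which is supported in $K$. Since $Z=E$ outside $K$, the maps $\Psi_N^{\pm1}$ stabilise as stated in (i), and this defines $\Psi$. Assertion (ii) is clear from the Hamiltonian and from $Z(e_i)=0$. The first part of (iii) holds because $\Psi_N^{-1}(E^{-t}\mathcal B)=Z^{-t}(\mathcal B)$ for $0\leq t\leq N$.

\subsubsection*{The rescaled maps}

For large $t$, the map $g_t=Z^tgZ^{-t}$ is defined near $\mathcal B$.

\begin{lemma}\label{lem-rescaled}
Let $L=2+4\Lambda$. There are $t_0$ and $C$, depending on $a$, such that
\[|g_t(z)|+|Dg_t(z)|\leq Ce^{Lat}\qquad\text{for all } t\geq t_0,\ z\in\mathcal B.\]
The same holds for $g^{-1}$.
\end{lemma}

\begin{proof}
Let $O$ be a union of small balls about the vertices, on which $g$ commutes with the flow. Let $u=Z^{-t}(z)$. As long as the orbit of $u$ stays in $O$, say up to time $s$, we have $g_t=g_{t-s}$ near $z$. For bounded $t$ the assertion follows from compactness. So we may assume that $t$ is large and that $u$ is not in the interior of $O$.

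Then $u$ is very close to an edge and stays away from its ends. After a fixed time $t_1$, both $u$ and $g(u)$ have therefore entered the linear zone. We replace $g,u,t$ by $g_{t_1},Z^{t_1}(u),t-t_1$, and may thus assume that $u=(x,y,w)$ and $g(u)$ lie in this zone.

An orbit which leaves the tube leaves $\mathcal B$ within a bounded time. Since $Z^t(u)\in\mathcal B$, we conclude that
\[|y|\leq Ce^{-t},\qquad|w|\leq Ce^{-t/2}.\]
Write $g=(X,Y,W)$. As $g$ preserves the axis, $Y$ and $W$ vanish on it. As $g$ is symplectic, $Dg$ also preserves the symplectic complement $\{dy=0\}$ of the axis, so $\partial_wY$ vanishes there too. By Taylor's formula, at $u$ we have
\begin{equation}\label{taylor}
|Y|+|\partial_xY|\leq Ce^{-t},\qquad|W|+|\partial_xW|+|\partial_wY|\leq Ce^{-t/2}.
\end{equation}

Let $t'=(1-2a)t-t_2$, where $t_2$ is a large constant. By \eqref{taylor}, the orbits of both $u$ and $g(u)$ stay in the linear zone up to time $t'$. So the derivative of $g_{t'}$ at $Z^{t'}(u)$ is the conjugate of $Dg(u)$ by $\mathrm{diag}(e^{-at'},e^{(1+a)t'},e^{t'/2})$. The only entries which grow under this conjugation are $\partial_xY$, by the factor $e^{(1+2a)t'}$, and $\partial_wY$ and $\partial_xW$, by the factor $e^{(1/2+a)t'}$.

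Hence $|Dg_{t'}|\leq Ce^{2at}$ and $|g_{t'}|\leq C$ at $Z^{t'}(u)$. The remaining conjugation by $Z^{t-t'}$ costs a factor of at most $e^{2\Lambda(t-t')}\leq Ce^{4\Lambda at}$. The map $g^{-1}$ satisfies the same hypotheses as $g$.
\end{proof}

\subsubsection*{The H\"older bound}

We fix $a$ so small that $4La\leq1-\beta$. Let $z\neq0$ lie in a small ball $B$, let $N$ be large, and put $u=\Psi_N^{-1}(z)$. Let $t_1$ and $t_2$ be the last times in $[0,N]$ at which the orbits of $u$ and $g(u)$, respectively, lie in $\mathcal B$. Both are at least $t_0$ if $B$ is small, and $|z|\leq4e^{-t_1/2}$.

For $t=\max(t_1,t_2)$ we have $\Psi_N=E^{-t}Z^t$ near both $u$ and $g(u)$. Conjugation by a dilation does not change derivatives, and so
\[D(\Psi_Ng\Psi_N^{-1})(z)=Dg_t(Z^t(u)).\]
If $t=t_1$, Lemma \ref{lem-rescaled} bounds this by $Ce^{Lat_1}$.

If $t=t_2>t_1$, we apply the lemma to $g^{-1}$ at the point $Z^t(g(u))\in\mathcal B$. A symplectic matrix and its inverse have the same norm, so we get the bound $Ce^{Lat_2}$. We also get
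\[4e^{(t_2-t_1)/2}=|Z^{t_2}(u)|\leq Ce^{Lat_2},\]
which implies $t_2\leq2t_1+C$ because $La\leq1/4$.

In both cases
\[|D(\Psi_Ng\Psi_N^{-1})(z)|\leq Ce^{2Lat_1}\leq C|z|^{-4La}\leq C|z|^{\beta-1},\]
where $C$ does not depend on $N$. The integral of $|z|^{\beta-1}$ over a segment of length $l$ is at most $Cl^\beta$. Hence $\Psi_Ng\Psi_N^{-1}$ is uniformly $\beta$-H\"older on $B$. The same argument applies to $g^{-1}$, and (iii) is proved. \qed

\begin{thebibliography}{99}

\bibitem{BK} K. Blakey, R. Krutowski, \emph{On the strong Arnold conjecture for Grassmannians}, arXiv:2611.09694.

\bibitem{BHS1} L. Buhovsky, V. Humili\`ere, S. Seyfaddini, \emph{A $C^0$ counterexample to the Arnold conjecture}, Invent. Math. \textbf{213} (2018), 759--809.

\bibitem{BHS2} L. Buhovsky, V. Humili\`ere, S. Seyfaddini, \emph{The action spectrum and $C^0$ symplectic topology}, Math. Ann. \textbf{380} (2021), 293--316.

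\bibitem{BO} L. Buhovsky, E. Opshtein, \emph{Some quantitative results in $C^0$ symplectic geometry}, Invent. Math. \textbf{205} (2016), 1--56.

\bibitem{Chaperon} M. Chaperon, \emph{Lois de conservation et g\'eom\'etrie symplectique}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{312} (1991), 345--348.

\bibitem{CE} K. Cieliebak, Y. Eliashberg, \emph{From Stein to Weinstein and Back}, Amer. Math. Soc., 2012.

\bibitem{CZ} C. Conley, E. Zehnder, \emph{The Birkhoff--Lewis fixed point theorem and a conjecture of V. I. Arnold}, Invent. Math. \textbf{73} (1983), 33--49.

\bibitem{EM} Y. Eliashberg, N. Mishachev, \emph{Introduction to the $h$-Principle}, Amer. Math. Soc., 2002.

\bibitem{Geiges} H. Geiges, \emph{An Introduction to Contact Topology}, Cambridge Univ. Press, 2008.

\bibitem{OneTwo} \emph{Hamiltonian diffeomorphisms with one or two fixed points}, arXiv:2612.09909.

\bibitem{Jiao} H. Jiao, \emph{A smooth Hamiltonian diffeomorphism with two fixed points on $S^2\times S^2$}, arXiv:2609.33626.

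\bibitem{Mat} S. Matsumoto, \emph{Arnold conjecture for surface homeomorphisms}, Topology Appl. \textbf{104} (2000), 191--214.

\bibitem{OAI} OpenAI, \emph{Three fixed points on the symplectic quadric threefold}, preprint, 2026, github.com/openai/math.

\bibitem{RO} Y. Rudyak, J. Oprea, \emph{On the Lusternik--Schnirelmann category of symplectic manifolds and the Arnold conjecture}, Math. Z. \textbf{230} (1999), 673--678.

\bibitem{Schwarz} M. Schwarz, \emph{On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. \textbf{193} (2000), 419--461.

\bibitem{SW} M. Starostka, N. Waterstraat, \emph{The $E$-cohomological Conley index, cup-lengths and the Arnold conjecture on $T^{2n}$}, arXiv:1708.09631.

\bibitem{Viterbo} C. Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. \textbf{292} (1992), 685--710.

\bibitem{Yorke} J. Yorke, \emph{Periods of periodic solutions and the Lipschitz constant}, Proc. Amer. Math. Soc. \textbf{22} (1969), 509--512.

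\end{thebibliography}

\end{document}
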